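\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{mth}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bfP}{\mathbf P}
\newcommand{\calF}{\mathscr F}
\newcommand{\calH}{\mathscr H}
\newcommand{\calN}{\mathscr N}
\newcommand{\calD}{\mathscr D}
\newcommand{\calP}{\mathscr P}
\newcommand{\calS}{\mathscr S}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Gibbs states of the planar Coulomb gas and Fock-Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30H20; 60G55; 82B21}
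\keywords{Gibbs state; Ginibre process; Fock-Sobolev space; nearly invariant subspace}

\begin{abstract}
We determine all infinite-volume Gibbs states of the two-dimensional one-component plasma at inverse temperature $\beta=2$. They are the mixtures of determinantal processes obtained by quantizing ellipses, parabolas, strips, half-planes and the plane. In particular, the Ginibre process is the only Gibbs state of unit density. Along the way we describe all nearly invariant subspaces, without common zeros, of the classical Fock space.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Boundary fields}
Let $D_r=\{|z|<r\}$ and $dA=dxdy/\pi$. Fix an integer $N\ge0$ and a harmonic function $h$ on $D_r$ such that $e^h$ is integrable. We denote by $\bfP_{r,N,h}$ the law of $N$ points in $D_r$ with joint density
\begin{equation}\label{gas}
\frac1Z\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_{j=1}^Ne^{-|\zeta_j|^2+h(\zeta_j)}.
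\end{equation}
This is the one-component plasma at inverse temperature $\beta=2$. The term $|\zeta|^2$ comes from a uniform background, and $h$ records the charges outside the disc.

Configurations carry the vague topology, and their laws the corresponding weak topology. A \textit{mixture} of a family of laws is the barycenter of a probability measure carried by the family. We call a point process in $\C$ a \textit{Gibbs state} if, for arbitrarily large $r$, the law of its restriction to $D_r$ is a mixture of laws $\bfP_{r,N,h}$.

This is a weak requirement. The canonical Dobrushin--Lanford--Ruelle (DLR) equations say that \eqref{gas} is the conditional law in $D_r$, given $N$ and the exterior configuration, where $h$ is the potential of the exterior charges. That potential is a conditionally convergent series, and one has to choose how to sum it. For any method which converges locally uniformly, $h$ is harmonic, so every solution of the resulting DLR equations is a Gibbs state in our sense.

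\subsection{Quantized conics}
Put $d\mu=e^{-|z|^2}dA$ and let $\calF=L^2_a(\mu)$ be the Fock space of entire functions. Write $af=f'$ and $a^*f=zf$, and
$$q=\frac{a+a^*}{\sqrt2},\qquad p=\frac{a-a^*}{i\sqrt2}.$$
We identify $\calF$ with $L^2(\R,dt)$ by the Bargmann transform, so that $q=t$ and $p=-i\,d/dt$. We also use $q,p$ as coordinates in the plane, with $z=(q-ip)/\sqrt2$.

Let $H\not\equiv0$ be a real \textit{convex} polynomial in $q,p$ of degree at most two. With symmetric ordering, $H$ is a self-adjoint operator in $\calF$. We define
$$\calF[H]=\text{the spectral subspace of $H$ for the half-line }(-\infty,0).$$
If $L$ is the reproducing kernel of $\calF[H]$, we write $\bfP[H]$ for the determinantal process with correlation kernel $L(z,w)e^{-|z|^2/2-|w|^2/2}$ relative to $dA$. Its intensity is at most $1$.

\begin{ex}
For $H=-1$ we obtain the \textit{Ginibre process}, $L=e^{z\bar w}$, and for $H=1$ the \textit{vacuum}, which has no points.

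We call $H$ \textit{elliptic} if its quadratic part is positive definite. Then
\begin{equation}\label{ell}
\calF[H]=G\cdot\Pol(N),\qquad G=e^{\tau z^2/2+bz},\quad|\tau|<1,\quad N\ge0,
\end{equation}
where $\Pol(N)$ consists of the polynomials of degree less than $N$. These are the elliptic Ginibre ensembles.

Up to Euclidean motions, the remaining kernels are
$$L(z,w)=e^{(z^2+\bar w^2)/2}\int_IF_\kappa(t-\sqrt2z)\overline{F_\kappa(t-\sqrt2w)}\,dt,$$
where $F_\kappa(s)=(4\pi^3)^{-1/4}\int_\R e^{i\kappa\xi^3/3-\xi^2/2+is\xi}\,d\xi$. The strip $H=q^2-c^2$ has $\kappa=0$ and $I=(-c,c)$; this is the process of Fyodorov, Khoruzhenko and Sommers \cite{FKS}. For $H=\kappa p^2-q$ we have $I=(0,\infty)$. This gives the error-function process \cite{FH} when $\kappa=0$, and Bender's process \cite{B} when $\kappa>0$.
\end{ex}

\subsection{Gibbs states}
Our main result says that there are no further examples.

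\begin{mth}\label{T1}
A point process is a Gibbs state if and only if it is a mixture of processes $\bfP[H]$.
\end{mth}

No stationarity, finiteness of energy, or bound on the boundary fields is assumed. As a consequence we settle the uniqueness problem at $\beta=2$. Write $n(r)$ for the expected number of points in $D_r$.

\begin{mth}\label{T2}
For every Gibbs state the density $\varrho=\lim_{r\to\infty}n(r)/r^2$ exists, and $\varrho\le1$ with equality only for the Ginibre process. A translation invariant Gibbs state is the mixture of the Ginibre process and the vacuum with weights $\varrho$ and $1-\varrho$.
\end{mth}

\begin{proof}[Proof that Theorem \ref{T1} implies Theorem \ref{T2}]
Let $H$ have degree $k$ and leading homogeneous part $H_k$. Then $r^{-k}H(\cdot+r\zeta)$ tends to the constant $H_k(\zeta)$, which is non-zero for almost every $\zeta$. By (F1) in Section \ref{scale}, the process $\bfP[H]$ seen from $r\zeta$ converges, together with its intensity, to the Ginibre process if $H_k(\zeta)<0$ and to the vacuum if $H_k(\zeta)>0$.

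The set $D_1\cap\{H_k<0\}$ has measure $\varrho_H\in\{0,\frac12,1\}$, and $\varrho_H=1$ only when $H$ is a negative constant. Now average over $\zeta\in D_1$ and over the mixing measure. By dominated convergence, $\varrho$ is the mean of $\varrho_H$. A translation invariant state is unchanged by this averaging, so it equals the limiting mixture.
\end{proof}

\subsection{Division spaces and microscopic limits}
A linear space of entire functions has the \textit{division property} if it contains $f/(z-\lambda)$ whenever it contains $f$ and $f(\lambda)=0$. A closed subspace of $\calF$ with this property will be called a \textit{division space}. The non-zero division spaces are also known as nearly invariant subspaces without common zeros.

\begin{mth}\label{T3}
The division spaces are precisely the spaces $\calF[H]$.
\end{mth}

The passage from Theorem \ref{T3} to Theorem \ref{T1} goes through the following compactness result.

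\begin{mth}\label{T4}
Suppose that $r_n\to\infty$. Any sequence $\bfP_{r_n,N_n,h_n}$ has a convergent subsequence. Each limit is either a process $\bfP[H]$, or a convex combination of the two ensembles \eqref{ell} having $N$ and $N+1$ points, for some $G$ and $N\ge0$.
\end{mth}

\subsection{Comments}
Our starting point is the construction of microscopic densities by Ameur and Seo \cite[Section 4]{AS}, which builds on \cite{AKM}. There a limiting kernel is obtained by normal families and is recognized as the reproducing kernel of a space embedded contractively in a Fock-Sobolev space. A point charge at the origin is handled by multiplying by a power of $z$. We let the charge be an arbitrary zero of an arbitrary function in the space. Removing it gains one step on the Fock-Sobolev scale. This gain keeps mass from escaping to infinity (Lemma \ref{iso}), and it allows us to differentiate Hadamard products in norm (Lemma \ref{had}).

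The conditional laws of the Ginibre process were studied in \cite{GP,BQ}. Lebl\'e \cite{Le} proved DLR equations for limit points of the planar gas at all temperatures; see \cite{Lw} for the general background. We know of no earlier uniqueness theorem for the planar equations, even at $\beta=2$. More is known on the line, see \cite{DHLM,EHL,KM} and the recent characterization by loop equations due to Bourgade and Huang \cite{BH}.

The closest planar classification known to us is that of the solutions to Ward's equation which are invariant under translations in one direction \cite{AKM,AKMW}. The universality theorems in \cite{HW,CW} identify the limit for a given potential, at a regular boundary point of its droplet. In our setting there is no droplet to start from.

Aleman, Baranov, Belov and Hedenmalm \cite{ABBH} described the backward shift invariant subspaces of Fock-type spaces. For nearly invariant subspaces they proved an ordering theorem when the growth is at most of zero exponential type, and showed that it can fail for larger growth. Theorem \ref{T3} covers the classical Fock space, which lies outside that range. It is a quantum counterpart of Sakai's classification of null quadrature domains \cite{S}. The link between division and commutators of finite rank on the line goes back to de Branges, cf.\ \cite{BR}, and the link between such commutators and differential equations is familiar from \cite{TW}.

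Our method is specific to $\beta=2$, and we do not treat subspaces with common zeros.

\section{Preliminary estimates}

In this section we collect some standard facts, and then study the effect of dividing out a zero.

\subsection{The Fock-Sobolev scale}\label{scale}
For $m\in\mathbb Z$ let $\calF_m$ be the space of entire functions with
$$\|f\|_m^2=\int|f|^2(1+|z|^2)^m\,d\mu<\infty.$$
We write $\|\cdot\|=\|\cdot\|_0$. The inner product, linear in the first slot, extends to a duality between $\calF_m$ and $\calF_{-m}$. The operators $a,a^*$ map $\calF_m$ to $\calF_{m-1}$, and an entire function $f$ belongs to $\calF_m$ if and only if $zf\in\calF_{m-1}$. On the line, $\calF_1$ consists of the $u$ with $u,qu,pu\in L^2$. The intersection of the $\calF_m$ is the Schwartz space $\calS$, and their union is $\calS'$.

A Euclidean motion acts unitarily by
$$f(z)\mapsto f(\alpha z+\beta)e^{-\alpha\bar\beta z-|\beta|^2/2},\qquad|\alpha|=1.$$
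It preserves each $\calF_m$ and the division property, and it transforms the polynomials $H$ by the same motion. We use the following facts, for which see \cite{F} and \cite[Section VIII.7]{RS}.

\begin{enumerate}[label=(F\arabic*)]
\item The operators $H$ are essentially self-adjoint on $\calS$. Hence, if $H_n\to H$ coefficientwise and $0$ is not an eigenvalue of $H$, the projections onto $\calF[H_n]$ converge strongly to the projection onto $\calF[H]$. The reproducing kernels then converge locally uniformly. Local uniform convergence of correlation kernels implies convergence in law.
\item Let $\ell=a^*-sa-\lambda$, where $|s|<1$ and $\lambda\in\C$. Then $\ell=\sqrt{1-|s|^2}\,Ma^*M^{-1}$ for a unitary operator $M$ (a metaplectic operator composed with a translation) which preserves each $\calF_m$.
\end{enumerate}

By (F2), $\ell:\calF_1\to\calF$ is bounded below, and if $u\in\calS'$ and $\ell u\in\calF_{-1}$ then $u\in\calF$. The map $\ell^*:\calF_1\to\calF$ is onto, with kernel spanned by $G=e^{\bar sz^2/2+\bar\lambda z}$. The first $N$ eigenfunctions of $\ell\ell^*$ span $G\cdot\Pol(N)$, so the polynomial multiples of $G$ are dense in $\calF$. Every elliptic $H$ has the form $c\,\ell\ell^*+c'$ with $c>0$. Thus the elliptic $H$ give exactly the spaces \eqref{ell}.

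The unitary operator $U_\kappa=e^{-i\kappa p^3/3}$ preserves $\calS$, commutes with $p$, and satisfies
\begin{equation}\label{airy}
U_\kappa qU_\kappa^*=q-\kappa p^2,\qquad\sqrt2\,U_\kappa^*a^*U_\kappa=t-\frac d{dt}-\kappa\frac{d^2}{dt^2}.
\end{equation}
Up to motions, the non-elliptic spaces $\calF[H]$ are therefore the spaces $U_\kappa L^2(I)$, where either $\kappa=0$ and $I$ is an interval, or $\kappa>0$ and $I=(0,\infty)$.

\begin{lem}\label{conic}
Suppose that $H$ is not elliptic.
\begin{enumerate}[label=(\alph*)]
\item The projection onto $\calF[H]$ is a strong limit of projections onto spaces \eqref{ell}.
\item If $f\in\calF$ is a polynomial multiple of an element of $\calF[H]$, then $f\in\calF[H]$.
\end{enumerate}
\end{lem}

\begin{proof}
Zero is not an eigenvalue of $H$, so (a) follows from (F1) with $H_n=H+(q^2+p^2)/n$. By \eqref{airy}, multiplication by a polynomial is conjugate under $U_\kappa$ to a differential operator. Such an operator does not increase supports, which gives (b).
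\end{proof}

\subsection{Removing a charge}

\begin{lem}\label{div}
There is an absolute constant $C$ such that, if $f$ is entire and $f(\lambda)=0$, then
$$\int_{|z|>\rho}\Big|\frac{f}{z-\lambda}\Big|^2d\mu\le C\int_{|z|>\rho-3}|f|^2\,d\mu,\qquad\rho\in\R.$$
\end{lem}

\begin{proof}
Put $g=f/(z-\lambda)$, so that $|g|\le|f|$ when $|z-\lambda|\ge1$. The function $|g|^2e^{-|z|^2+|z-\lambda|^2}$ is the squared modulus of an entire function, so its means over circles about $\lambda$ increase. Hence the integral of $|g|^2d\mu$ over $\{|z-\lambda|<1\}$ is at most $C$ times the integral over $\{1<|z-\lambda|<2\}$. If the first set meets $\{|z|>\rho\}$, the second lies in $\{|z|>\rho-3\}$.
\end{proof}

\begin{lem}\label{clos}
The closure of a subspace of $\calF$ with the division property is a division space. Each $\calF[H]$ is a division space.
\end{lem}

\begin{proof}
Let $f_n\to f\not\equiv0$ in $\calF$ and $f(\lambda)=0$. By Hurwitz's theorem, $f_n$ has a zero $\lambda_n\to\lambda$. The functions $g_n=f_n/(z-\lambda_n)$ are bounded in $\calF$ by Lemma \ref{div}, so they converge weakly to $g=f/(z-\lambda)$. This proves the first claim.

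The spaces \eqref{ell} clearly have the division property. For the others, take projections $P_n\to P$ as in Lemma \ref{conic}(a). Given $f=Pf$, put $f_n=P_nf$. Then $\ip g{(1-P)v}=\lim\ip{g_n}{(1-P_n)v}=0$ for every $v$.
\end{proof}

\begin{lem}\label{had}
Let $\calH$ be a division space. If $f\in\calH\cap\calF_3$ has infinitely many zeros, then $zf$ and $f'$ belong to $\calH$.
\end{lem}

\begin{proof}
Assume that $f\not\equiv0$. For each zero $\lambda$ of $f$, the space $\calH$ contains
$$\frac{\lambda^2f}{\lambda-z}-\lambda f=\frac{\lambda zf}{\lambda-z}.$$
On $\{|z|\le|\lambda|/2\}$ this function is dominated by $2|zf|$. On the complement its norm is $O(|\lambda|^{-1})$, by Lemma \ref{div} applied to $zf\in\calF_2$. Letting $\lambda\to\infty$, we obtain $zf\in\calH$.

Since $|f|\le\|f\|e^{|z|^2/2}$, there are $O(\rho^2)$ zeros in $D_\rho$, counted with multiplicity. Logarithmic differentiation of the Hadamard product gives
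\begin{equation}\label{hp}
f'=(\alpha_\rho+\beta_\rho z)f+\sum_{|\lambda|<\rho}\frac f{z-\lambda}+E_\rho,\qquad E_\rho=f\sum_{|\lambda|\ge\rho}\frac{z^2}{\lambda^2(z-\lambda)},
\end{equation}
where $\alpha_\rho=O(\rho)$ and $\beta_\rho=O(\log\rho)$. Thus $f'-E_\rho\in\calH$, and it remains to show that $E_\rho\to0$ in $\calF$.

On $\{|z|\le\rho/2\}$ we have $|E_\rho|\le C|z^2f|/\rho$. On $\{|z|>\rho/2\}$ we estimate the other terms of \eqref{hp}. There $f'$ and $zf$ have norms $O(\rho^{-2})$. The functions $f$ and $f/(z-\lambda)$ have norms $O(\rho^{-3})$, uniformly in $\lambda$, by Lemma \ref{div}. Altogether $\|E_\rho\|=O(1/\rho)$.
\end{proof}

\section{Classification of division spaces}

In this section we prove Theorem \ref{T3}. By Lemma \ref{clos}, we only need to identify a given division space $\calH\ne\{0\}$. We write $\calN=\calH\cap\calF_3$.

\subsection{Spaces containing a Gaussian}

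\begin{lem}\label{gauss}
If some element of $\calH$ has finitely many zeros, then $\calH=\calF$ or $\calH$ has the form \eqref{ell}.
\end{lem}

\begin{proof}
After dividing out the zeros we find a zero-free $G\in\calH$. By Hadamard's theorem we can take $G=e^{\tau z^2/2+bz}$, and $|\tau|<1$ since $G\in\calF$.

Suppose that $\calH$ consists of polynomial multiples of $G$. By division, if a degree occurs then so do all lower degrees. As the polynomial multiples of $G$ are dense, the lemma follows in this case.

Otherwise there is $f\in\calH$ with $f/G$ transcendental. By Picard's theorem we may subtract a multiple of $G$ so that $f$ has infinitely many zeros. After dividing out three of them, $f\in\calN$. Suppose that $z^jG\in\calH$. Picard's theorem gives $c\ne0$ such that $f-cz^jG$ has infinitely many zeros. Applying Lemma \ref{had} to this function and to $f$, we get $z^{j+1}G\in\calH$. By induction and density, $\calH=\calF$.
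\end{proof}

Until the last paragraph of this section, we assume that
\begin{equation}\label{star}
\text{$\calN$ is dense in $\calH$, and every element of $\calH$ has infinitely many zeros.}
\end{equation}
This assumption is invariant under motions. Let $P$ be the orthogonal projection onto $\calH$, and let $\calD$ be the closure of $\calN$ in $\calF_1$. By Lemma \ref{had}, both $a$ and $a^*$ map $\calD$ into $\calH$.

\subsection{Division on the real line}

\begin{lem}\label{index}
If $\ell=a^*-sa-\lambda$ with $|s|<1$, then $\ell\calD$ is a closed subspace of $\calH$ of codimension one.
\end{lem}

\begin{proof}
The operators $\ell:\calD\to\calH$ are bounded below and depend continuously on $(s,\lambda)$. By stability of the semi-Fredholm index, the codimension of the range is constant. Take $s=\lambda=0$. The range contains all $f\in\calN$ with $f(0)=0$. Since $\calN$ is dense and has no common zeros, the range is the hyperplane $\{f\in\calH:f(0)=0\}$.
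\end{proof}

We now let $s$ approach the unit circle.

\begin{lem}\label{res}
For $\lambda=\pm i$, the operator $(1-P)(q-\lambda)^{-1}P$ has rank at most one.
\end{lem}

\begin{proof}
Let $W\subset\calN$ be two-dimensional. For $\eps>0$ the operator $\ell_\eps=q-i\eps p-\lambda$ is a multiple of one of those in Lemma \ref{index}. Hence there are a unit vector $g_\eps\in W$ and $u_\eps\in\calD$ with $\ell_\eps u_\eps=g_\eps$.

The functions $v_\eps=(q-\lambda)^{-1}g_\eps$ are bounded in $\calF_1$, and $\ell_\eps(u_\eps-v_\eps)=i\eps pv_\eps$. Since $[q,p]=i$, we have
$$\|\ell_\eps w\|^2=\|qw\|^2+\|(\eps p+\im\lambda)w\|^2+\eps\|w\|^2,\qquad w\in\calF_1.$$
Thus $\|u_\eps-v_\eps\|=O(\sqrt\eps)$. Any limit point $g$ of the $g_\eps$, as $\eps\to0$, is a unit vector in $W$ with $(q-\lambda)^{-1}g\in\calH$. So $(1-P)(q-\lambda)^{-1}$ has rank at most one on $\calN$, and by density on $\calH$.
\end{proof}

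\subsection{Commutators}
For a real linear combination $\ell$ of $q$ and $p$, consider $X_\ell=i[\ell,P]:\calF_1\to\calF_{-1}$. This is the Hermitian form
$$\ip{X_\ell u}v=i\big(\ip{Pu}{\ell v}-\ip{\ell u}{Pv}\big),\qquad u,v\in\calF_1.$$

\begin{lem}\label{rank}
The form $X_\ell$ has rank at most two, and it is not definite on any two-dimensional subspace.
\end{lem}

\begin{proof}
By a rotation we can assume that $\ell=q$. With $J=(q-i)^{-1}$ we have
\begin{equation}\label{comm}
\ip{X_qu}v=i\ip{(PJ-JP)(q-i)u}{(q+i)v}.
\end{equation}
Here $PJ-JP=PJ(1-P)-(1-P)JP$. Both terms have rank at most one, by Lemma \ref{res} and by taking adjoints.

Put $g=(q-i)u$ and suppose that $PJ(1-P)g=0$, which is at most one linear condition on $u$. Then $Pu=Pw$, where $w=JPg$. Therefore
\begin{align*}
\tfrac12\ip{X_qu}u&=\im\ip{qu}{Pu}=\im\ip{Pg}w+\|Pw\|^2\\
&=-\|w\|^2+\|Pw\|^2\le0.
\end{align*}
Exchanging $P$ and $1-P$, we see that $X_q\ge0$ on another subspace of codimension at most one.
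\end{proof}

Let $V\subset\calF_{-1}$ be the span of the ranges of $X_q$ and $X_p$. It is finite-dimensional.

\begin{lem}\label{bdry}
If $|s|<1$ and both $u$ and $(a^*-sa)u$ belong to $V$, then $u=0$.
\end{lem}

\begin{proof}
We first note that $V$ annihilates both $\calD$ and $\calH^\perp\cap\calF_1$. For $\calD$ this holds because $q$ and $p$ map $\calD$ into $\calH$. By symmetry and the density of $\calD$, they also map $\calH^\perp\cap\calF_1$ into $\calH^\perp$, which gives the second assertion.

The functions $G_\lambda=e^{\bar sz^2/2+\bar\lambda z}$ span a dense subspace, so we can fix $\lambda$ with $PG_\lambda\ne0$. Put $\ell=a^*-sa-\lambda$. Since $\ell u\in V\subset\calF_{-1}$, we have $u\in\calF$. As $u$ annihilates $\calD$, it lies in $\calH^\perp$.

Choose $v\in\calF_1$ with $\ell^*v=u$. Both $Pv$ and $PG_\lambda$ are orthogonal to $\ell\calD$, so they are proportional by Lemma \ref{index}. After subtracting a multiple of $G_\lambda$ from $v$, we have $v\in\calH^\perp\cap\calF_1$. Then $\|u\|^2=\ip u{\ell^*v}=\ip{\ell u}v=0$.
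\end{proof}

Let $\mathbf u=(u_1,\dots,u_d)$ be a basis of $V$, written as a row, and let $u\otimes v$ denote the map $w\mapsto\ip wv\,u$. Then
$$X_q=\sum A_{jk}\,u_j\otimes u_k,\qquad X_p=\sum B_{jk}\,u_j\otimes u_k,$$
where $A$ and $B$ are Hermitian matrices. Their ranges span $\C^d$, so $\ker A\cap\ker B=\{0\}$.

Since $[q,p]$ is a scalar, the Jacobi identity gives $[p,X_q]=[q,X_p]$ as maps $\calS\to\calS'$. In terms of the row $\mathbf w=p\mathbf uA-q\mathbf uB$, this reads $\sum w_k\otimes u_k=\sum u_k\otimes w_k$. By linear independence of the $u_k$, there is a Hermitian matrix $C$ such that
\begin{equation}\label{ode}
p\mathbf uA-q\mathbf uB=\mathbf uC.
\end{equation}

\begin{lem}\label{pencil}
After a rotation, one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $X_q=0$.
\item $V$ has a basis $u,v$ with $X_q=u\otimes v+v\otimes u$ and $X_p=\sigma\,u\otimes u$, where $\sigma=\pm1$.
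\end{enumerate}
\end{lem}

\begin{proof}
If $A$ and $B$ are linearly dependent over $\R$, we are in case (a). Assume that they are independent, so that $d\ge2$.

Suppose that $A\xi=\omega B\xi$, where $\xi\ne0$ and $\im\omega>0$. Then $u=\mathbf uB\xi\ne0$, and \eqref{ode} gives $(\omega p-q)u\in V$. But $q-\omega p$ is a multiple of $a^*-sa$ with $|s|<1$, which contradicts Lemma \ref{bdry}. Hence $\det(A-\omega B)\ne0$ when $\im\omega>0$. For real $\omega$, the rank of $A-\omega B$ is at most two by Lemma \ref{rank}. It follows that $d=2$.

The real quadratic form $\det(\alpha A+\beta B)$ is non-positive by Lemma \ref{rank}. It is not negative definite, since $\det(A-\omega B)$ would then vanish somewhere in the upper half-plane. After a rotation we thus have $\det B=0$, and then the coefficient of $\alpha\beta$ vanishes too.

Choose the basis so that $B=\operatorname{diag}(\sigma,0)$. The coefficient of $\alpha\beta$ is $\sigma A_{22}$, so $A_{22}=0$. Moreover $A_{21}\ne0$, since $A$ and $B$ have no common kernel. Now take $u=u_1$ and $v=\frac12A_{11}u_1+A_{21}u_2$.
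\end{proof}

\subsection{Identification of the conic}

\begin{lem}\label{strip}
In case (a), $\calH=L^2(I)$ for an interval $I$.
\end{lem}

\begin{proof}
By \eqref{comm}, $P$ commutes with the resolvent of $q$. Hence $\calH=L^2(E)$ for a measurable set $E$. Suppose that $E$ is not an interval, up to a null set. Then there are $t_1<t_2$ such that $E\cap(-\infty,t_1)$, $(t_1,t_2)\setminus E$ and $E\cap(t_2,\infty)$ all have positive measure.

Choose a bounded, compactly supported $f$, vanishing outside $E\setminus(t_1,t_2)$, with
$$\int_{-\infty}^{t_1}fe^{-t^2/2}\,dt=1=-\int_{t_2}^\infty fe^{-t^2/2}\,dt.$$
The function $g(t)=-e^{t^2/2}\int_{-\infty}^tf(y)e^{-y^2/2}\,dy$ has compact support and satisfies $\sqrt2\,a^*g=f$. The division property gives $g\in L^2(E)$. This is impossible, since $g$ does not vanish on $(t_1,t_2)$.
\end{proof}

\begin{lem}\label{parab}
In case (b), after a motion, $\calH=U_\kappa L^2(0,\infty)$ for some $\kappa>0$.
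\end{lem}

\begin{proof}
Equation \eqref{ode} becomes
$$(p-c)u=\gamma v,\qquad(p-\bar c)v=(\sigma q+\delta)u,$$
with $\gamma,\delta\in\R$ and $c\in\C$. We may take $c$ real. Indeed, if $\gamma\ne0$ we can add an imaginary multiple of $u$ to $v$ without changing $X_q$. If $\gamma=0$, then $u$ is a multiple of $e^{ict}$, which is tempered only for real $c$. After a translation, $c=\delta=0$, and
\begin{equation}\label{sys}
pu=\gamma v,\qquad pv=\sigma qu.
\end{equation}

If $\gamma=0$, then $v$ is a polynomial in $t$ of degree two. This contradicts $v\in\calF_{-1}$, because the translate by $n$ of a fixed test function has $\calF_1$-norm $O(n)$. Hence $\gamma\ne0$.

Put $\kappa=\sigma/\gamma$ and $T=q-\kappa p^2$. By \eqref{sys} we have $Tu=0$ and, on $\calS$,
$$i[T,P]=X_q-\kappa(pX_p+X_pp)=(1-\kappa\sigma\gamma)X_q=0.$$
By \eqref{airy}, the projection $P'=U_\kappa^*PU_\kappa$ commutes with $q$ on $\calS$. As in Lemma \ref{strip}, it is multiplication by an indicator function $\mathbf 1_E$.

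The distribution $u'=U_\kappa^*u$ is annihilated by $q$, so it is a non-zero multiple of the Dirac mass at $0$. The identity $i[p,P']=\sigma\,u'\otimes u'$ then says that the derivative of $\mathbf 1_E$ is also such a multiple. So $E$ is a half-line with endpoint $0$. Rotating by $\pi$ if necessary, we can assume that $\kappa>0$.

It remains to exclude $E=(-\infty,0)$. The function
$$\psi(t)=e^{-t/(2\kappa)}\Ai\big(\kappa^{-1/3}(t+\tfrac1{4\kappa})\big)$$
solves $\kappa\psi''+\psi'=t\psi$ and decays rapidly as $t\to+\infty$. Let $\chi$ be smooth, with $\chi=0$ for $t\le-2$ and $\chi=1$ for $t\ge-1$, and put $g=U_\kappa(\chi\psi)$. By \eqref{airy}, $zg$ belongs to $U_\kappa L^2(-\infty,0)$, while $g$ does not. This space therefore lacks the division property.
\end{proof}

We can now finish the proof of Theorem \ref{T3}, and we drop the assumption \eqref{star}. By Lemma \ref{gauss}, we may suppose that all elements of $\calH$ have infinitely many zeros. Each of them is then a cubic polynomial times an element of $\calN$. By Lemma \ref{clos}, the closure $\calH_0$ of $\calN$ is a non-zero division space, and it satisfies \eqref{star}. Lemmas \ref{pencil}, \ref{strip} and \ref{parab} show that $\calH_0=\calF[H]$ with $H$ non-elliptic. Finally, $\calH=\calH_0$ by Lemma \ref{conic}(b). \qed

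\section{Construction of Gibbs states}

In this section we prove Theorems \ref{T4} and \ref{T1}.

\subsection{Limiting kernels}
Write $e^{h_n}=|G_n|^2$, with $G_n$ holomorphic and zero-free in $D_{r_n}$. Let $\calP_n=G_n\cdot\Pol(N_n)$, with the norm of $L^2(D_{r_n},\mu)$, and let $L_n$ be its reproducing kernel. The process $\bfP_{r_n,N_n,h_n}$ is determinantal with kernel $L_n(z,w)e^{-|z|^2/2-|w|^2/2}$.

The sub-mean inequality on discs of radius one gives
\begin{equation}\label{sub}
L_n(z,z)e^{-|z|^2}\le(1-e^{-1})^{-1}<2,\qquad|z|<r_n-1.
\end{equation}
After passing to a subsequence, $L_n$ converges locally uniformly to a positive semidefinite kernel $L$, and the processes converge in law. Let $\calH_*$ be the Hilbert space with reproducing kernel $L$, and let $\|\cdot\|_*$ be its norm. The following lemma is the construction from \cite{AKM,AS}.

\begin{lem}\label{contr}
The space $\calH_*$ is contractively embedded in $\calF$. Along a subsequence, each $f\in\calH_*$ is a locally uniform limit of functions $f_n\in\calP_n$ with bounded norms. Conversely, any such limit $f$ belongs to $\calH_*$, and $\|f\|_*\le\liminf\|f_n\|_{\calP_n}$.
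\end{lem}

\begin{proof}
For $f=\sum c_jL(\cdot,w_j)$, take $f_n=\sum c_jL_n(\cdot,w_j)$. Then $\|f_n\|_{\calP_n}\to\|f\|_*$, and Fatou's lemma gives $\|f\|\le\|f\|_*$. The first two claims follow by density and a diagonal argument. For the last one, pass to the limit in
\[
\Big|\sum\bar c_jf_n(w_j)\Big|^2\le\|f_n\|_{\calP_n}^2\sum\bar c_jc_kL_n(w_j,w_k).\qedhere
\]
\end{proof}

Let $\calH_1$ be the null space of the non-negative form $\|f\|_*^2-\|f\|^2$ on $\calH_*$. It is a closed subspace of $\calF$, and the two inner products agree on $\calH_1\times\calH_*$.

\begin{lem}\label{iso}
If $f\in\calH_*$ and $f(\lambda)=0$, then $f/(z-\lambda)\in\calH_1$. In particular, $\calH_1$ is a division space.
\end{lem}

\begin{proof}
Assume that $f\not\equiv0$ and take $f_n\to f$ as in Lemma \ref{contr}. By Hurwitz's theorem, $f_n$ has a zero $\lambda_n\to\lambda$. Since $G_n$ is zero-free, $g_n=f_n/(z-\lambda_n)$ belongs to $\calP_n$, and $g_n\to g=f/(z-\lambda)$ locally uniformly.

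The integral of $|g_n|^2d\mu$ over $D_{r_n}\setminus D_\rho$ is $O(\rho^{-2})$, uniformly in $n$. Hence $\|g_n\|_{\calP_n}\to\|g\|$. Lemma \ref{contr} now gives $g\in\calH_*$ and $\|g\|_*\le\|g\|\le\|g\|_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Theorem \ref{T3}, $\calH_1=\calF[H]$ for some $H$. If $\calH_1\ne\{0\}$, it contains a function which does not vanish at $0$. Lemma \ref{iso} then shows that $\calH_*\subset\calH_1+z\calH_1$.

If $\calH_1\ne\{0\}$ and $H$ is not elliptic, Lemma \ref{conic}(b) gives $\calH_*=\calH_1$, so the limit is $\bfP[H]$. If $\calH_1=G\cdot\Pol(N)$ with $N\ge1$, then $\calH_*\subset G\cdot\Pol(N+1)$. If $\calH_1=\{0\}$, then the non-zero elements of $\calH_*$ have no zeros. In that case $\dim\calH_*\le1$, and the same inclusion holds with $N=0$ and a suitable $G$.

In the last two cases, let $e$ be a unit vector of $\calF$ which lies in $G\cdot\Pol(N+1)$ and is orthogonal to $G\cdot\Pol(N)$. Then $L$ is the kernel of $G\cdot\Pol(N)$ plus $\theta\,e(z)\overline{e(w)}$, for some $\theta\in[0,1]$. All correlation functions are affine in $\theta$, because the added term has rank one. So the limit is the stated convex combination.
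\end{proof}

\subsection{Gibbs states are mixtures}
Let $\bfP$ be a Gibbs state, and let $r_n\to\infty$ be radii as in the definition. The laws of intensity at most $2$ form a compact metrizable set $\mathcal K$. By \eqref{sub}, $\mathcal K$ contains the restriction to $D_{r_n-1}$ of each $\bfP_{r_n,N,h}$. Thus the restriction of $\bfP$ to $D_{r_n-1}$ is the barycenter of a probability measure $\nu_n$ on $\mathcal K$, carried by these restricted laws.

Along a subsequence $\nu_n\to\nu$, and the barycenter of $\nu$ is $\bfP$. Each point of the support of $\nu$ is a limit of laws $\bfP_{r_n,N_n,h_n}$, so it is described by Theorem \ref{T4}. Conditioning each such law on its total number of points turns it into a process $\bfP[H]$. Hence $\bfP$ is a mixture of these processes.

\subsection{Mixtures are Gibbs states}
Let $\bfP$ be a mixture of processes $\bfP[H]$ and fix $r$. By Lemma \ref{conic}(a), $\bfP$ is a limit of finite convex combinations $\bfP_n$ of ensembles \eqref{ell}. Conditioning on the points outside $D_r$, we see that the restriction of $\bfP_n$ to $D_r$ is a mixture of laws $\bfP_{r,N,h}$. These restrictions converge to that of $\bfP$, since $\bfP$ almost surely has no points on $\partial D_r$.

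Fix $N\ge1$ and consider the part with $N$ points in $D_r$. Regard the mixing measures as measures on the compact set of probability measures on $\overline D_r^{\,N}$, and take a limit point. It is carried by limits $\mathbf Q=\lim_k\bfP_{r,N,h_k}$ which give full mass to the open polydisc. It remains to show that each such $\mathbf Q$ has the form \eqref{gas}.

The density of $\bfP_{r,N,h_k}$ relative to $\mu^{\otimes N}$ is $|\Phi_k|^2$, where
$$\Phi_k=\prod_{i<j}(\zeta_i-\zeta_j)\prod_jG_k(\zeta_j)$$
and $G_k$ is holomorphic and zero-free in $D_r$. The $\Phi_k$ form a normal family. A limit $\Phi$ gives the density $|\Phi|^2$ of $\mathbf Q$, so $\Phi\not\equiv0$.

Fix $\zeta_2,\dots,\zeta_N$ such that $\Phi(\cdot,\zeta_2,\dots,\zeta_N)\not\equiv0$. Along a subsequence, suitable constant multiples of $G_k$ converge locally uniformly away from these points, and hence in all of $D_r$ by the maximum principle. The limit $G$ is not identically zero, so it is zero-free by Hurwitz's theorem. Thus $\Phi$ is a constant multiple of $\prod_{i<j}(\zeta_i-\zeta_j)\prod_jG(\zeta_j)$. By Fubini's theorem $|G|^2$ is integrable, and $\mathbf Q=\bfP_{r,N,h}$ with $h=\log|G|^2$. This completes the proof of Theorem \ref{T1}. \qed

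\end{document}
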